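# Three-dimensional gravity water waves of large amplitude

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that steady, doubly periodic, genuinely three-dimensional water waves without surface tension exist at large amplitude. In deep water, smooth curves of such waves bifurcate from a dense subset of the entire global branch of Stokes waves. Hence every Stokes wave on that branch is a limit of three-dimensional waves, and so is the wave of greatest height with its 120° corner. In finite depth we prove a global bifurcation theorem for diamond waves. The proofs rest on a normal form for the linearized operator that needs no smallness assumption.

## 1. Introduction

In the moving frame and in dimensionless variables, an irrotational travelling gravity wave is a potential $\Phi$ and an elevation $\eta$ satisfying

$$
\Delta\Phi=0\ \text{ for }-h<z<\eta,\qquad \partial_n\Phi=0\ \text{ on the boundary},\qquad \tfrac12|\operatorname{grad}\Phi|^2+\mu\eta=\tfrac12\ \text{ on }z=\eta. \tag{1}
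$$

Here $\mu>0$ measures gravity and $h\in(0,\infty]$ is the depth. If $h=\infty$, then $\operatorname{grad}\Phi\to(1,0,0)$ as $z\to-\infty$.

The functions $\eta$ and $\Phi-x$ have period $2\pi$ in the direction of propagation $x$ and period $2\pi/\tau$ in the transverse direction. We write the transverse coordinate as $y/\tau$. Thus $(x,y)\in\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$, and the horizontal gradient is $\nabla=(\partial_x,\tau\partial_y)$.

Let $\psi$ be the surface trace of $\Phi-x$. We seek $U=(\psi,\eta)$ in

$$
\mathcal X=\{(\psi,\eta)\in C^\infty(\mathbb T^2)^2:\ \psi\text{ odd in }x,\ \eta\text{ even in }x,\ \text{both even in }y\}.
$$

A solution is *plane* if it is independent of $y$, and *three-dimensional* if $\eta$ depends on $y$. A three-dimensional solution is invariant in no horizontal direction. Indeed, by symmetry the only possibility would be $\eta=\eta(y)$, which forces $\Phi=x$ and $\eta=0$. A *diamond wave* is a solution invariant under $(x,y)\mapsto(x+\pi,y+\pi)$.

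### 1.1 Previous results

Without surface tension, the three-dimensional problem is not elliptic and has small divisors.

- Plotnikov [P1] constructed small waves in finite depth when a certain combination of the parameters is rational; see the account in [IP1].
- Iooss and Plotnikov [IP1] constructed small diamond waves in deep water, for almost every $\tau$ and a Cantor-like set of amplitudes. They later treated asymmetric waves [IP2].
- Alazard and Métivier [AM] proved, without a smallness assumption, that sufficiently regular symmetric waves satisfying a Diophantine condition are smooth.
- Feola, Montalto and Terracina [FMT] constructed small time-quasi-periodic waves.

All these existence results concern a neighbourhood of the flat surface. Bifurcation of three-dimensional waves from Stokes waves of finite amplitude was found by approximate and numerical methods in [SY, MSY]. To my knowledge it has not been proved.

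With surface tension the problem is elliptic, and small waves were constructed in [RS, CN]. The first global bifurcation theorem for three-dimensional inviscid waves is the recent one of Hilder, To and Wahlén [HTW]. It requires positive surface tension.

For plane waves the global theory is classical. We use the following facts about the deep-water *Stokes branch*. For (S1) and (S2) see [BDT] and [BT, Chapters 9–11]. For (S3) see also [T, AFT, P2].

**(S1)** There is a continuous path $\sigma\mapsto(U_\sigma,\mu_\sigma)$, $\sigma\ge0$, of smooth symmetric plane waves with $1-2\mu_\sigma\eta_\sigma>0$, starting at $(0,1)$. Near each point it has a local parameter in which $\mu$ and the conformally parametrized profile are real analytic. By elliptic regularity this holds in every Sobolev space. Near $\sigma=0$ the local parameter is Stokes's amplitude $\alpha$:

$$
\eta=\alpha\cos x+\tfrac12\alpha^2\cos2x+O(\alpha^3),\qquad \mu=1-\alpha^2+O(\alpha^3). \tag{2}
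$$

**(S2)** Outside a discrete set of $\sigma$, the wave is *nondegenerate*: the linearized plane problem at fixed $\mu$ has no nonzero symmetric solution. This property does not depend on how the surface is parametrized. Near a nondegenerate wave, $\mu$ is a local parameter.

**(S3)** Along a sequence $\sigma_j\to\infty$, the fluid speed at the crest tends to zero, and $\eta_{\sigma_j}$ converges uniformly to a wave of greatest height with a 120° corner.

### 1.2 New results

**Theorem 1 (large amplitude).** *Let $h=\infty$. For every nonempty open interval $I\subset(0,\infty)$ and every $\tau_*>0$, there are $\sigma\in I$, $\tau_0>\tau_*$ and a smooth curve*

$$
(-\varepsilon_0,\varepsilon_0)\ni\varepsilon\longmapsto (U(\varepsilon),\mu(\varepsilon),\tau(\varepsilon))\in\mathcal X\times\mathbb R^2
$$

*of solutions of (1), equal to $(U_\sigma,\mu_\sigma,\tau_0)$ at $\varepsilon=0$, such that*

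$$
\eta(\varepsilon)=\eta_\sigma(x)+\varepsilon\chi(x)\cos y+O(\varepsilon^2)\quad\text{in }C^\infty,\qquad \chi\not\equiv0 .
$$

*These waves are three-dimensional for all $0<|\varepsilon|<\varepsilon_0$.*

*Consequently, every wave on the Stokes branch is a $C^\infty$ limit of three-dimensional doubly periodic gravity waves. Moreover, there is a sequence of such waves whose minimal surface speed tends to zero and whose surfaces converge uniformly to a wave of greatest height.*

For the second theorem, let $V_1$ be the longitudinal velocity at the surface, and let $-a$ be the vertical pressure gradient there. Write $\|\cdot\|_s$ for the $H^s(\mathbb T^2)$ norm. For $p=(U,\mu,\tau,h)$ with $V_1,a>0$, put

$$
\mathcal N_s(p)=\|U\|_s+|\log\mu|+|\log\tau|+\sup\Big(\frac1{V_1}+\frac1a\Big)+|\log h|+\sup\frac1{h+\eta}.
$$

The last two terms are omitted in deep water.

**Theorem 2 (global bifurcation).** *There is an absolute constant $s_*$ with the following property. Fix a rational $r_0>0$. For $\mu_0>0$ with $\mu_0^2+r_0^2>1$, set $\tau_0=r_0/\mu_0$ and define $h_0$ by the dispersion relation*

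$$
\mu_0\sqrt{1+\tau_0^2}\,\tanh\Big(h_0\sqrt{1+\tau_0^2}\Big)=1.
$$

*For all but countably many such $\mu_0$, a smooth curve $p(\varepsilon)$ of diamond waves bifurcates from $(0,\mu_0,\tau_0,h_0)$, with $\eta=\varepsilon\cos x\cos y+O(\varepsilon^2)$.*

*This curve continues globally. For small $\varepsilon_1>0$, there is a connected set $\mathcal C$ of smooth three-dimensional diamond waves that contains $p(\varepsilon_1)$, is disjoint from $\{p(\varepsilon):0<\varepsilon<\varepsilon_1\}$, and satisfies at least one of the following:*

*(a) $\mathcal N_{s_*}$ is unbounded on $\mathcal C$;*

*(b) the $C^\infty$ closure of $\mathcal C$ contains a plane solution, possibly flat.*

Theorem 1 is the main result. Its waves have short transverse period, and we give no lower bound for $\varepsilon_0$. We do not identify them with the particular branches computed in [SY, MSY].

In Theorem 2 the new part is the global statement; the local statement is in the spirit of [P1]. The parameters $\mu,\tau,h$ all vary along $\mathcal C$, and we do not decide which alternative occurs.

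### 1.3 Method

Two numbers $r$ and $\kappa$, both depending on the wave, govern the linearized operator at high frequency. Its divisors behave like $rm-n^2+\kappa$ with $m,n\in\mathbb N$. If

$$
qr\in\mathbb Z,\qquad q\kappa\notin\mathbb Z \tag{3}
$$

for some positive integer $q$, these divisors are bounded away from zero. We therefore solve the equations on a level set of $r$, letting the periods adjust.

Freezing such constants is an idea of Plotnikov [P1] and Plotnikov–Toland [PT]. The coordinates of Section 3.1 and the descent method come from [PT, IP1], and [AM] gives a paradifferential version. We give a short form of the descent, with tame estimates at arbitrary amplitude (Sections 3–4). We then show that condition (3), a simple kernel and transversality hold simultaneously at a dense set of Stokes waves (Section 5).

## 2. Equations and conventions

Let $Gu=\sqrt{1+|\nabla\eta|^2}\,\partial_nv$ be the Dirichlet–Neumann operator. Here $v$ is the harmonic extension of $u$, with zero normal derivative at the bottom, or with decaying gradient if $h=\infty$. The principal symbol of $G$ is

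$$
G_1(\xi)=\sqrt{(1+|\nabla\eta|^2)|\xi|^2-(\nabla\eta\cdot\xi)^2}.
$$

For any *state* $p=(U,\mu,\tau,h)$, not necessarily a solution, define

$$
B=\frac{G\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad V=(1,0)+\nabla\psi-B\nabla\eta,\qquad a=\mu+V\cdot\nabla B .
$$

Problem (1) is equivalent to $F(p)=0$, where

$$
F(p)=\Big(G\psi-\eta_x,\ \ \psi_x+\mu\eta+\tfrac12|\nabla\psi|^2-\tfrac12(1+|\nabla\eta|^2)B^2\Big)\in\mathcal X .
$$

At a solution, $(V,B)$ is the surface velocity and $-a$ is the vertical pressure gradient.

A state is *admissible* if $V_1>0$, $a>0$ and $h+\eta>0$. The waves in (S1) are admissible. Their surface speed does not vanish, so $V_1>0$. The pressure is superharmonic, so $a>0$ by Hopf's lemma.

The shape derivative formula [L] reads

$$
d_\eta G[\dot\eta]\psi=-G(B\dot\eta)-\operatorname{div}\big((\nabla\psi-B\nabla\eta)\dot\eta\big).
$$

It gives, at every state,

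$$
F':=d_UF=\begin{pmatrix}1&0\\-B&1\end{pmatrix}\begin{pmatrix}G&-\operatorname{div}(V\,\cdot\,)\\ V\cdot\nabla&a\end{pmatrix}\begin{pmatrix}1&-B\\0&1\end{pmatrix}. \tag{4}
$$

So $F'$ is symmetric in $L^2$. With $u=\dot\psi-B\dot\eta$, the equation $F'\dot U=(\dot F_1,\dot F_2)$ is equivalent to

$$
\mathcal Lu=\dot F_1+\operatorname{div}\big(a^{-1}V(\dot F_2+B\dot F_1)\big),\qquad \dot\eta=a^{-1}(\dot F_2+B\dot F_1-V\cdot\nabla u), \tag{5}
$$

where

$$
\mathcal Lu=Gu+\operatorname{div}\big(a^{-1}V\,(V\cdot\nabla u)\big).
$$

**Tame estimates.** Put $|p|_s=1+\|U\|_s$. The letter $d$ denotes a large number independent of $s$, which may be increased finitely many times. Constants $C_s$ depend only on $s$ and on an upper bound for $\mathcal N_d(p)$.

- A function $g(p)$ on $\mathbb T^2$ is *tame* if $\|g\|_s\le C_s|p|_{s+d}$.
- A *symbol of degree $m$* is homogeneous of degree $m$ in $\xi$, and each of its $\xi$-derivatives is tame uniformly on $|\xi|=1$. We write $\operatorname{Op}$ for the standard quantization, with a cutoff near $\xi=0$.
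- An operator $T(p)$ has *order $m$* if it maps $H^{s+m}$ to $H^s$ for all real $s$, and

$$
\|Tu\|_s\le C_s\big(\|u\|_{s+m}+|p|_{s+d}\|u\|_d\big)\qquad(s\ge d).
$$

Orders add under composition. We use two standard facts, neither of which needs smallness.

**(T1)** The following operations are smooth and tame in Hamilton's sense [H, Part II]: products, powers of positive functions, composition, inversion of diffeomorphisms, solution of ordinary differential equations, and solution of coercive elliptic boundary problems. Their constants are controlled by low norms and the relevant lower bounds. In particular $F,B,V,a$ are smooth tame maps; see [L] for $G$. In deep water the elliptic estimate follows in the same way, by applying tangential derivatives to the flattened problem and using the energy inequality.

**(T2)** If $f,g$ are symbols of degrees $m,m'$, then $\operatorname{Op}(f)$ has order $m$, and

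$$
\operatorname{Op}(f)\operatorname{Op}(g)-\operatorname{Op}(fg-i\partial_\xi f\cdot\partial g)
$$

has order $m+m'-2$ [IP1, Appendix F]. Here $\partial$ is the coordinate gradient on $\mathbb T^2$.

Angle brackets with a subscript denote averages. We write $\partial_\theta^{-1}f$ for the mean-zero primitive of $f-\langle f\rangle_\theta$, and similarly for $\partial_t^{-1}$.

## 3. A normal form at an arbitrary admissible state

### 3.1 Coordinates

Solve

$$
\partial_xY=\tau(V_2/V_1)(x,Y),\qquad Y(0,\beta)=\beta.
$$

The function $V_2/V_1$ is odd in each variable, so $Y$ is even in $x$ and odd in $\beta$. In particular $Y(\pi,\beta)=Y(-\pi,\beta)$, so $Y$ is periodic in $x$. Thus $(x,\beta)$ are coordinates on the torus, and $V\cdot\nabla\beta=0$.

In these coordinates put

$$
\varphi=\frac{\sqrt{a\,G_1(\nabla\beta)}}{V_1},\qquad \bar\varphi(\beta)=\langle\varphi\rangle_x,\qquad \frac1r=\langle\bar\varphi^{-2}\rangle_\beta, \tag{6}
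$$

$$
\theta=\frac1{\bar\varphi}\int_0^x\varphi\,dx,\qquad t=r\int_0^\beta\bar\varphi^{-2}\,d\beta .
$$

The map $(x,y)\mapsto(\theta,t)$ is a tame diffeomorphism of $\mathbb T^2$ that commutes with both reflections. Since $V$ is independent of $\mu$ and $\partial_\mu a=1$, we have

$$
\partial_\mu r>0. \tag{7}
$$

In the new coordinates $V\cdot\nabla=(V_1\varphi/\bar\varphi)\partial_\theta$. The coefficient of $\partial_\theta^2$ in $\mathcal L$ is therefore

$$
\rho=G_1(\nabla\beta)/\bar\varphi^2=G_1(\nabla t)/r.
$$

**Lemma 3.** *In the coordinates $(\theta,t)$,*

$$
M:=\rho^{-1}\mathcal L=\partial_\theta^2+S,\qquad S=\operatorname{Op}(S_1+S_0)+(\text{order }-1),
$$

*where $S_j$ is a symbol of degree $j$, and $S_1=r$ at $\xi=(0,\pm1)$.*

*Proof.* It suffices to expand $G$ in this way, with principal symbol $G_1(\xi_1\nabla\theta+\xi_2\nabla t)$. We follow the classical factorization argument and keep track of the constants.

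Let $3\delta=\min\{1,\min(h+\eta)\}$. For $-2\delta\le z\le0$, let $v(\theta,t,z)$ be the harmonic extension of $u$, evaluated at height $\eta+z$. Then

$$
(\partial_z^2+A_1\partial_z+A_2)v=0,\qquad Gu=(1+|\nabla\eta|^2)\partial_zv|_{z=0}-\nabla\eta\cdot\nabla u .
$$

Here $A_j$ is a differential operator of order $j$ on $\mathbb T^2$, with tame coefficients independent of $z$. By (T1),

$$
\|v\|_{L^2_zH^{s+1/2}}+\|\partial_zv\|_{L^2_zH^{s-1/2}}\le C_s(\|u\|_s+|p|_{s+d}\|u\|_d). \tag{8}
$$

For $z\le-\delta$, interior estimates for harmonic functions bound $\|v\|_s+\|\partial_zv\|_s$ by $C_s|p|_{s+d}\|u\|_d$ alone.

Let $a_j$ be the principal symbol of $A_j$. Then $a_1$ is imaginary. By ellipticity, $n^2+a_1n+a_2=0$ has a root $n_1$ with $\operatorname{Re}n_1\ge c|\xi|$, and $2n_1+a_1$ is elliptic. By (T2) we can choose $n_0$ of degree zero so that, with $\mathsf N=\operatorname{Op}(n_1+n_0)$, the operator

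$$
R_0=\mathsf N^2+A_1\mathsf N+A_2
$$

has order zero.

Take a cutoff $\vartheta(z)$ equal to $1$ on $[-\delta,0]$ and to $0$ near $-2\delta$. The function $\tilde v=\vartheta(\partial_z-\mathsf N)v$ solves

$$
(\partial_z+\mathsf N+A_1)\tilde v=f:=-\vartheta R_0v+\vartheta'(\partial_z-\mathsf N)v .
$$

Apply $\langle D\rangle^s$ and Gårding's inequality. The commutator with $\langle D\rangle^s$ is bounded in $L^2$ by $C_s(\|\tilde v\|_s+|p|_{s+d}\|\tilde v\|_d)$. After interpolation,

$$
\frac d{dz}\|\tilde v\|_s^2+c\|\tilde v\|_{s+1/2}^2\le C_s\big(\|f\|_{s-1/2}^2+|p|_{s+d}^2\|\tilde v\|_d^2\big).
$$

Integrate in $z$, use (8) with $s-1$ in place of $s$, and use the interior estimate for the term containing $\vartheta'$. This gives

$$
\|\tilde v(0)\|_s\le C_s(\|u\|_{s-1}+|p|_{s+d}\|u\|_d).
$$

Hence $\partial_zv|_{z=0}=\mathsf Nu$ up to an operator of order $-1$. ∎

Define

$$
\kappa=\Big\langle S_0+\frac r2\,\partial_{\xi_1}^2S_1+\frac14(\partial_{\xi_1}S_1)^2\Big\rangle_{\theta,t}\quad\text{at }\xi=(0,1). \tag{9}
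$$

The symbols $S_j$ are invariant under $(\theta,\xi_1)\mapsto(-\theta,-\xi_1)$ and under $(t,\xi_2)\mapsto(-t,-\xi_2)$. They also satisfy $\overline{S_j(\xi)}=S_j(-\xi)$. So (9) has the same value at $\xi=(0,-1)$, and $\kappa$ is real. By (T1), $r$ and $\kappa$ are smooth functions of $p$.

### 3.2 Descent

Let $\Lambda=(1-\partial_\theta^2-\partial_t^2)^{1/2}$, and put

$$
L=\partial_\theta^2+r\Lambda+\tilde\kappa,\qquad \tilde\kappa=\kappa-r^2/2 .
$$

Write $T\equiv T'$ if

$$
T-T'=QM+R,
$$

where $Q$ has finite order and $R$ has order $-1/2$. This relation is preserved by *left* multiplication by operators of order zero.

**Proposition 4.** *There are operators $W,W'$ of order zero such that $LW\equiv0$ and $W'W\equiv1$.*

*Proof.* **Step 1: three rules.** Put $E=\Lambda^{-1}\partial_\theta$. The Fourier multiplier $Z=E(\Lambda-\partial_\theta^2)^{-1}$ has order $-3/2$, because $\langle\xi\rangle+\xi_1^2\ge2\langle\xi\rangle^{1/2}|\xi_1|$. Hence

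$$
E=Z(\Lambda+S)-ZM\equiv0 .
$$

This gives the following rules.

1. If $T$ has order $-1$, then $T\partial_\theta=(T\Lambda)E\equiv0$.
2. If $f$ has degree zero and vanishes at $\xi=(0,\pm1)$, then $\operatorname{Op}(f)\equiv0$. Indeed, $f$ is divisible by $\xi_1/|\xi|$.
3. $E\partial_\theta\equiv-\Lambda^{-1}S\equiv-r$, by rule 2.

**Step 2: decomposition of $M$.** The symbol $(S_1-r|\xi|)/(i\xi_1)$ is smooth of degree zero. By symmetry, its $\theta$-average is odd in $\xi_1$. We can therefore write

$$
S_1=r|\xi|+i\xi_1b+b_1\,\xi_1^2/|\xi|,
$$

where $b$ and $b_1$ have degree zero, $\langle b\rangle_\theta=0$, and $b_1$ is independent of $\theta$. Set $c=S_0+rb_1$. Since $M\equiv0$, rule 3 yields

$$
L\equiv-\operatorname{Op}(b)\partial_\theta+\operatorname{Op}(\tilde\kappa-c). \tag{10}
$$

At $\xi=(0,\pm1)$ we have $\partial_{\xi_1}S_1=ib$ and $\langle\partial_{\xi_1}^2S_1\rangle_\theta=r+2b_1$. So (9) says that

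$$
\tilde\kappa=\langle c-b^2/4\rangle_{\theta,t}\quad\text{at }\xi=(0,\pm1). \tag{11}
$$

**Step 3: removal of the first-order term.** Write $\hat\xi=\xi/|\xi|$. For a symbol $f$ of degree zero, (T2) gives

$$
[L,\operatorname{Op}(f)]=2\operatorname{Op}(f_\theta)\partial_\theta+\operatorname{Op}\big(f_{\theta\theta}-ir\,\hat\xi\cdot\partial f\big)+(\text{order }-1). \tag{12}
$$

Take

$$
w=\exp\Big(\tfrac12\partial_\theta^{-1}b+\frac{i\hat\xi_2}{r}\,\partial_t^{-1}\langle c-b^2/4\rangle_\theta\Big),
$$

so that $2w_\theta=bw$. By (10), (12) and rules 1 and 2,

$$
L\operatorname{Op}(w)\equiv\operatorname{Op}(\omega w),\qquad \omega=\tfrac12b_\theta+\tfrac14b^2-ir\hat\xi_2\frac{w_t}{w}+\tilde\kappa-c .
$$

By (11) and the choice of $w$, the average $\langle\omega\rangle_\theta$ vanishes at $\xi=(0,\pm1)$.

**Step 4: removal of the remaining term.** Put

$$
g=(2r)^{-1}\partial_\theta^{-1}\omega,\qquad W=\operatorname{Op}(w)+\operatorname{Op}(gw)E .
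$$

The commutators of $E$ with $\operatorname{Op}(b)$ and $\operatorname{Op}(c)$ have order $-1$. So (10) and rules 1 and 3 give $EL\equiv r\operatorname{Op}(b)$. Since $L$ commutes with $E$, (12) and rule 3 give

$$
\begin{aligned}
L\operatorname{Op}(gw)E&=[L,\operatorname{Op}(gw)]E+\operatorname{Op}(gw)EL\\
&\equiv\operatorname{Op}\big(-2r(gw)_\theta+rgwb\big)=\operatorname{Op}(-2rg_\theta w).
\end{aligned}
$$

Thus $LW\equiv\operatorname{Op}(\langle\omega\rangle_\theta\,w)\equiv0$ by rule 2. Finally $W\equiv\operatorname{Op}(w)$, so $W'=\operatorname{Op}(1/w)$ satisfies $W'W\equiv1$. ∎

**Remark 5.** We shall need three further properties of this construction.

- Along a smooth finite-dimensional family of states, $G$ is a smooth family of classical pseudodifferential operators. All the operators above, including the remainders, are built from such families and the fixed multiplier $Z$. They are therefore smooth in the parameters, in the operator norms given by their orders.
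- The operators $L,M,W,W'$ commute with $\theta\mapsto-\theta$. After averaging the identities over this reflection, so do the remainders.
- At a plane state, all the operators commute with translations in $t$.

## 4. An inverse function theorem

Fix a positive integer $q$ and $r_0>0$ with $qr_0\in\mathbb Z$. Let

$$
\mathcal M=\{p\text{ admissible}:\ r(p)=r_0,\ q\kappa(p)\notin\mathbb Z\}.
$$

By (7), the equation $r=r_0$ locally determines $\mu$ as a smooth function of the other variables. So $\mathcal M$ is a manifold with charts in $\mathcal X\times\mathbb R^j$. In deep water $j=1$ and the chart is $(U,\tau)$. In finite depth $j=2$ and the chart is $(U,\tau,h)$.

On $\mathcal M$, constants may also depend on a lower bound for $\operatorname{dist}(\kappa,q^{-1}\mathbb Z)$.

**Proposition 6.** *For $p\in\mathcal M$ there are $P$ of finite order and $K$ of order $-1/2$ such that*

$$
1=PF'+K. \tag{13}
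$$

*Consequently*

$$
\|\dot U\|_s\le C_s\big(\|F'\dot U\|_{s+d}+|p|_{s+d}\|\dot U\|_d\big), \tag{14}
$$

*the kernel of $F':\mathcal X\to\mathcal X$ is finite-dimensional, and the range is its orthogonal complement.*

*Proof.* Suppose that the symbol of $L$ satisfies $|L(\xi)|\le1$ at $\xi\in\mathbb Z^2$. Then $\xi_1^2=r\langle\xi\rangle+O(1)$, so

$$
\langle\xi\rangle-|\xi_2|=\frac{1+\xi_1^2}{\langle\xi\rangle+|\xi_2|}=\frac r2+O(\langle\xi\rangle^{-1}).
$$

It follows that

$$
L(\xi)=r|\xi_2|-\xi_1^2+\kappa+O(\langle\xi\rangle^{-1}).
$$

Since $r|\xi_2|-\xi_1^2\in q^{-1}\mathbb Z$, the symbol is bounded away from zero for large $|\xi|$. So $L$ has an inverse of order zero, modulo a projection onto finitely many Fourier modes.

Proposition 4 now gives $W\equiv0$, and then $1\equiv0$. In the original coordinates this reads $1=P_0\mathcal L+K_0$, with $K_0$ of order $-1/2$. Iterating,

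$$
1=(1+K_0+K_0^2)P_0\mathcal L+K_0^3.
$$

Recovering $\dot U$ from $u$ by (5) costs one derivative. This proves (13), and (14) follows by interpolation.

By (14) and Rellich's theorem, the kernel is finite-dimensional and the range is closed in $\mathcal X$. By the symmetry of $F'$, the annihilator of the range consists of the distributions $\zeta$, with the parities of $\mathcal X$, such that $F'\zeta=0$. Such a distribution satisfies $\zeta=K\zeta$, so it is smooth. The Hahn–Banach theorem finishes the proof. ∎

**Proposition 7.** *Let $\mathcal E\subset\mathcal X$ be a finite-dimensional subspace, and let $g:\mathcal M\to\mathbb R^{j+\dim\mathcal E}$ be smooth. If the differential of*

$$
\mathcal P:\mathcal M\times\mathcal E\to\mathcal X\times\mathbb R^{j+\dim\mathcal E},\qquad \mathcal P(p,e)=(F(p)-e,\ g(p)),
$$

*is injective at $(p_0,0)$, then $\mathcal P$ is a smooth local diffeomorphism there.*

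*Proof.* In a chart, the differential $D(p)$ differs from $F'(p)\oplus\mathrm{id}$ by a tame operator of finite rank. It therefore has index zero and satisfies (14).

We claim that there are $C$, $s_1$ and a neighbourhood of $p_0$ on which

$$
\|v\|_d\le C\|D(p)v\|_{s_1}. \tag{15}
$$

If not, there are $p_i\to p_0$ and $v_i$ with $\|v_i\|_d=1$ and $D(p_i)v_i\to0$, both limits being in $C^\infty$. By (14), $v_i$ is bounded in every $H^s$. A subsequence then converges to a nonzero element of $\ker D(p_0)$, which is a contradiction.

So $D(p)$ is injective, hence bijective, near $p_0$. By (14) and (15), its inverse satisfies tame estimates. The identity

$$
D(p)^{-1}-D(p')^{-1}=D(p)^{-1}\big(D(p')-D(p)\big)D(p')^{-1}
$$

shows that the family of inverses is continuous.

The Nash–Moser theorem [H, II.3.1.1 and III.1.1.1] states that a smooth tame map between tame Fréchet spaces is a local diffeomorphism if its differential has a continuous tame family of inverses on an open set. This proves the proposition. ∎

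Both propositions remain true, with the same proofs, when $\mathcal X$ is replaced by its subspace of diamond-symmetric functions.

## 5. The transverse spectrum of Stokes waves

### 5.1 The invariants of a plane wave

For an admissible plane solution, put

$$
\gamma=\sqrt{1+\eta'^2},\qquad k=-\frac{\eta''}{\gamma^3},\qquad f=\frac a{\gamma V_1^2},\qquad J=\langle\gamma\sqrt f\,\rangle_x .
$$

From $B=V_1\eta'$ and $\gamma^2V_1^2=1-2\mu\eta$ one finds $a=(\mu+V_1^2\eta'')/\gamma^2$. Hence

$$
f=\frac{\mu}{\gamma(1-2\mu\eta)}-k. \tag{16}
$$

Formula (6) gives $t=y$, $d\theta=J^{-1}\gamma\sqrt f\,dx$ and $r=\tau J^2$. Therefore

$$
M=\partial_\theta^2-\frac{f_\theta}{2f}\partial_\theta+\frac{J^2}\gamma G,\qquad S_1=\sqrt{J^2f\xi_1^2+r^2\xi_2^2}-\frac{if_\theta}{2f}\xi_1 .
$$

The symbol of $G$ at $\xi_1=0$ is $e^{-imy}Ge^{imy}$, so it is unaffected by changing the variable $x$. In the variable $x$, the operators in Lemma 3 are

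$$
A_1=-\gamma^{-2}(2\eta'\partial_x+\eta''),\qquad A_2=\gamma^{-2}(\partial_x^2+\tau^2\partial_y^2).
$$

At $\xi_1=0$ they give $n_1=\tau|\xi_2|/\gamma$ and $n_0=\eta''/(2\gamma^4)$. Thus $S_0=-J^2k/2$ there, and (9) becomes

$$
\kappa=\frac{J^2}2\langle f-k\rangle_\theta-\frac1{16}\big\langle(f_\theta/f)^2\big\rangle_\theta . \tag{17}
$$

In particular, $\kappa$ does not depend on $\tau$. At a flat state, in any depth,

$$
r=\mu\tau,\qquad\kappa=\mu^2/2. \tag{18}
$$

Call a function of $\sigma$ *analytic* if it is analytic in the local parameters of (S1). If such a function is constant on a subinterval, it is constant on its whole interval of definition.

**Lemma 8.** *Along the Stokes branch, $J$ and $\kappa$ are analytic, and $\kappa$ is constant on no interval.*

*Proof.* Analyticity follows on writing the integrals in the conformal variable. By (2) and (16), up to errors $O(\alpha^3)$,

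$$
\gamma=1+\tfrac14\alpha^2(1-\cos2x),\qquad k=\alpha\cos x+2\alpha^2\cos2x,
$$

$$
f=1+\alpha\cos x+\tfrac14\alpha^2(3+5\cos2x).
$$

To the same accuracy,

$$
J=1+\tfrac9{16}\alpha^2,\quad \langle\gamma f^{3/2}\rangle_x=1+\tfrac{25}{16}\alpha^2,\quad \langle\gamma f^{1/2}k\rangle_x=\tfrac14\alpha^2,\quad \langle(f_\theta/f)^2\rangle_\theta=\tfrac12\alpha^2 .
$$

Since $J\langle\,\cdot\,\rangle_\theta=\langle\gamma f^{1/2}\,\cdot\,\rangle_x$, formula (17) gives

$$
\kappa=\tfrac12+\tfrac{29}{32}\alpha^2+O(\alpha^3),
$$

which is not constant. ∎

### 5.2 Neutral wavenumbers

At the Stokes wave $U_\sigma$,

$$
\mathcal L\big(u(x)e^{imy}\big)=(\mathcal L_{\sigma,\ell}u)e^{imy},\qquad \ell=m\tau .
$$

We regard $\mathcal L_{\sigma,\ell}$ as an operator on odd functions of $x$. It is self-adjoint and elliptic of order two. Its quadratic form is

$$
\min_{v|_{\rm surface}=u}\iint(v_x^2+v_z^2+\ell^2v^2)\,dx\,dz-\int\frac{V_1^2}a\,u'^2\,dx . \tag{19}
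$$

For $\ell>0$, the $\ell$-derivative of this form is $2\ell\iint v^2$, which is positive. In conformal variables the operator depends analytically on $(\sigma,\ell)$.

Call $\ell>0$ *neutral* if $\ker\mathcal L_{\sigma,\ell}\ne0$, and *simple* if this kernel is one-dimensional.

**Lemma 9.** *Fix $\Sigma>0$. There are analytic functions $\ell_n:[0,\Sigma]\to(0,\infty)$, defined for all large $n$ and increasing in $n$, such that the sufficiently large neutral values are exactly the $\ell_n(\sigma)$. All of them are simple. Moreover,*

$$
r_n:=J^2\ell_n=n^2-\kappa+e_n,\qquad |e_n|+|e_n'|=O(1/n), \tag{20}
$$

*where the derivative is taken in any smooth local parameter and the bound is locally uniform. Finally, $r_n(0)=n\sqrt{n^2-1}$.*

*Proof.* Put $\varrho=J^2\ell$, and consider the window $|\sqrt\varrho-n|\le\frac12$ for a large integer $n$. Choose $m=n^2$ and $\tau=\ell/m$. Then $r=\varrho/m=1+O(1/n)$. As $n$ varies, the states therefore stay in one compact family, parametrized by $(\sigma,r)\in[0,\Sigma]\times[\frac12,2]$. Below, $\partial_\sigma$ denotes differentiation in a local parameter.

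Restrict all operators to functions $u(\theta)e^{imt}$ with $u$ odd, as Remark 5 allows. On this space an operator of order $-1/2$ has $L^2$ norm $O(m^{-1/2})=O(1/n)$. For the remainders in Proposition 4, the same bound holds for their derivatives in $(\sigma,r)$.

If $Mu=0$, Proposition 4 gives

$$
LWu=Ru,\qquad u=W'Wu+R'u,
$$

with $R,R'$ of order $-1/2$. So $v=Wu$ determines $u$, and

$$
(L-T)v=0,\qquad T=R(1-R')^{-1}W',\qquad \|T\|+\|\partial_\sigma T\|+\|\partial_rT\|=O(1/n).
$$

The eigenvalue of $L$ on $\sin(j\theta)e^{imt}$ is

$$
L_j=-j^2+r\sqrt{1+j^2+m^2}+\kappa-r^2/2 .
$$

For $j\ne n$ we have $|L_j|\ge c(n+j)$, and the first derivatives of $1/L_j$ in $(\sigma,r)$ are uniformly bounded. For $j=n$,

$$
L_n=\varrho-n^2+\kappa+\delta_n(r),\qquad \delta_n=\tfrac12r(1-r)+O(n^{-2})=O(1/n),\qquad \delta_n'=O(1).
$$

Eliminate the Fourier coefficients of $v$ with $j\ne n$ by a Neumann series. The solution space then has dimension at most one, and it is nonzero only if

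$$
\varrho-n^2+\kappa(\sigma)=\mathcal R_n(\sigma,\varrho), \tag{21}
$$

where

$$
|\mathcal R_n|+|\partial_\sigma\mathcal R_n|=O(1/n),\qquad \partial_\varrho\mathcal R_n=O(n^{-2}).
$$

Here we used $\partial_\varrho=m^{-1}\partial_r$. Hence the window contains at most one neutral value. That value is simple and has $\varrho=n^2+O(1)$, so it is far from the ends of the window.

Consider the set of $\sigma\in[0,\Sigma]$ for which the window does contain a neutral value.

- It is closed, because invertibility of $\mathcal L_{\sigma,\ell}:H^2\to L^2$ is an open condition.
- It is open. A simple eigenvalue is analytic in $(\sigma,\ell)$ and has positive $\ell$-derivative by (19), so the implicit function theorem applies. This also shows that $\ell_n$ is analytic.
- It contains $0$, because $\mathcal L_{0,\ell}\sin nx=(\sqrt{n^2+\ell^2}-n^2)\sin nx$ and $J(0)=1$.

The set is therefore all of $[0,\Sigma]$. Equation (21) and its derivative give (20). ∎

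### 5.3 Choice of the bifurcation point

**Proposition 10.** *Given $I$ and $\tau_*$, there are $\sigma\in I$ and positive integers $n,q$ such that:*

1. *$U_\sigma$ is nondegenerate and $\ell_n(\sigma)>\tau_*$;*
2. *$qr_n(\sigma)\in\mathbb Z$ and $q\kappa(\sigma)\notin\mathbb Z$;*
3. *no multiple $m\ell_n(\sigma)$ with integer $m\ge2$ is neutral;*
4. *$dr_n/d\mu\ne0$ at $\sigma$.*

*Proof.* By (S2) and Lemma 8, we may shrink $I$ to a compact interval of nondegenerate waves, parametrized by $\mu$, on which $d\kappa/d\mu\ne0$. Apply Lemma 9 with $I\subset[0,\Sigma]$. For $N$ large, on $I$ we have

$$
\ell_n>\tau_*,\qquad |de_n/d\mu|<|dr_n/d\mu|\qquad\text{for all }n\ge N. \tag{22}
$$

We claim that property 2 holds with $n=N$ for some $q$ and some $\sigma\in I$. Suppose not. Then, for every $q$, we have $q\kappa\in\mathbb Z$, and hence $qe_N\in\mathbb Z$, at every point of

$$
I_q=\{\sigma\in I:\ qr_N(\sigma)\in\mathbb Z\}.
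$$

Between consecutive points of $I_q$, the strictly monotone function $r_N$ changes by exactly $1/q$. By (22), $e_N$ changes by less than $1/q$. So $e_N$ takes a single rational value on $I_q$.

The sets $I_q$ become dense in $I$ as $q\to\infty$. Hence $e_N$ is a rational constant on $I$. By analyticity it is the same constant on $[0,\Sigma]$. But

$$
e_N(0)=N\sqrt{N^2-1}-N^2+\tfrac12
$$

is irrational. This contradiction proves the claim.

Fix such $\sigma$ and $q$. If $m\ell_N(\sigma)$ is neutral for an integer $m\ge1$, it equals $\ell_n(\sigma)$ for some $n\ge N$. Then $qr_n=mqr_N\in\mathbb Z$, so $q(\kappa-e_n)\in\mathbb Z$. Since $e_n\to0$ and $q\kappa\notin\mathbb Z$, this happens for only finitely many $n$.

Take the largest such $n$. It has properties 2 and 3. Properties 1 and 4 follow from the choice of $I$ and from (22). ∎

## 6. Proof of Theorem 1

Take $\sigma,n,q$ from Proposition 10, and set

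$$
\mu_0=\mu_\sigma,\qquad \tau_0=\ell_n(\sigma),\qquad r_0=r_n(\sigma).
$$

Then $p_0=(U_\sigma,\mu_0,\tau_0)$ belongs to $\mathcal M$. Write the nearby Stokes waves as $U^\mu$.

Expand an element of $\ker F'(p_0)$ in the functions $\cos my$. Nondegeneracy excludes $m=0$, and property 3 excludes $m\ge2$. So the kernel is spanned by one vector

$$
\zeta=(u+B\chi,\ \chi)\cos y,\qquad \chi=-V_1u'/a,\qquad \|\zeta\|_0=1,
$$

where $u$ spans $\ker\mathcal L_{\sigma,\tau_0}$. Since $u$ is odd and nonzero, $\chi\not\equiv0$.

**Reduction.** On $\mathcal M\times\mathbb R$ consider

$$
\mathcal P(p,\lambda)=\big(F(p)-\lambda\zeta,\ (U,\zeta)_{L^2},\ \mu\big).
$$

Note that $\partial_\tau F=0$ at plane states. A vector in the kernel of $d\mathcal P(p_0,0)$ therefore satisfies

$$
\dot\mu=0,\qquad F'\dot U=\dot\lambda\zeta,\qquad (\dot U,\zeta)_{L^2}=0.
$$

Pairing with $\zeta$ gives $\dot\lambda=0$, and then $\dot U=0$. Tangency to $\mathcal M$ gives $J^2\dot\tau=0$. So Proposition 7 applies.

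Write $\mathcal P^{-1}(0,\varepsilon,\mu)=(p(\varepsilon,\mu),\lambda(\varepsilon,\mu))$. It remains to solve the scalar equation $\lambda(\varepsilon,\mu)=0$, which we do as in the Crandall–Rabinowitz theorem.

By uniqueness,

$$
p(0,\mu)=\big(U^\mu,\ \mu,\ r_0/J(\mu)^2\big),\qquad \lambda(0,\mu)=0 .
$$

Hence $\lambda=\varepsilon\tilde\lambda(\varepsilon,\mu)$ with $\tilde\lambda$ smooth. Differentiating $F=\lambda\zeta$ in $\varepsilon$ at $\varepsilon=0$ gives

$$
F'(p(0,\mu))\,\partial_\varepsilon U=\tilde\lambda(0,\mu)\zeta,\qquad(\partial_\varepsilon U,\zeta)_{L^2}=1 . \tag{23}
$$

At $\mu=\mu_0$ this forces $\tilde\lambda=0$ and $\partial_\varepsilon U=\zeta$.

**Transversality.** Put

$$
\Gamma(\mu,\tau)=\big(F'(U^\mu,\mu,\tau)\zeta,\zeta\big)_{L^2}.
$$

At a plane state, only $G$ depends on $\tau$ in (4). So $\partial_\tau\Gamma>0$ at $(\mu_0,\tau_0)$, by (19).

Along the curve $\tau=\ell_n(\mu)$, the operator $F'$ has a smooth family of null vectors passing through $\zeta$. Differentiating and pairing with $\zeta$ shows that

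$$
\frac d{d\mu}\Gamma(\mu,\ell_n(\mu))=0\quad\text{at }\mu_0.
$$

Now differentiate (23) in $\mu$ and pair with $\zeta$. At $\mu_0$ this gives

$$
\partial_\mu\tilde\lambda=\frac d{d\mu}\Gamma\Big(\mu,\frac{r_0}{J^2}\Big)=\partial_\tau\Gamma\cdot\frac d{d\mu}\,\frac{r_0-r_n}{J^2}=-\frac{\partial_\tau\Gamma}{J^2}\,\frac{dr_n}{d\mu}\ne0 .
$$

The implicit function theorem gives a smooth function $\mu(\varepsilon)$ with $\tilde\lambda(\varepsilon,\mu(\varepsilon))=0$. The states $p(\varepsilon,\mu(\varepsilon))$ solve (1), and

$$
U=U_\sigma+\varepsilon\zeta+\varepsilon\mu'(0)\,\partial_\mu U^\mu+O(\varepsilon^2).
$$

The translation $y\mapsto y+\pi$ preserves $\mathcal X$, commutes with $F$, leaves $r$ and $\kappa$ unchanged, and sends $\zeta$ to $-\zeta$. By uniqueness, $\lambda$ is odd in $\varepsilon$. So $\mu(\varepsilon)$ is even and $\mu'(0)=0$. This proves the first assertion.

For the last two assertions, take small intervals $I$ around the given parameter, or around the parameters $\sigma_j$ of (S3). On each resulting curve, take $\varepsilon\ne0$ sufficiently small. Since $\varepsilon$ is chosen after $\tau_0$, the convergence also holds in the unscaled transverse variable. ∎

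## 7. Proof of Theorem 2

We now work in finite depth and in the diamond-symmetric subspace. Choose $q$ with $qr_0\in\mathbb Z$, and put $\kappa_0=\mu_0^2/2$.

### 7.1 The local curve

Exclude the countably many $\mu_0$ with $q\kappa_0\in\mathbb Z$. By (18), $p_0=(0,\mu_0,\tau_0,h_0)$ then belongs to $\mathcal M$.

Let $H=h_0/\mu_0$, and let $z_n(H)$ be the positive root of $z\tanh(Hz)=n^2$. For $n\ge1$ and $m\ge0$, the function $\sin nx\cos my$ lies in $\ker\mathcal L$ exactly when

$$
\mu_0^2n^2+r_0^2m^2=z_n(H)^2 .
$$

The case $n=m=1$ holds by the definition of $h_0$, and it makes $H$ a strictly monotone function of $\mu_0$. Eliminating $\mu_0$, the condition becomes

$$
z_n(H)^2-n^2z_1(H)^2=r_0^2(m^2-n^2).
$$

For $n=1$ this forces $m=1$. For $n\ge2$ the left side is analytic in $H$. It is not constant, since it equals

$$
n^4-n^2-4n^2e^{-2H}(1+o(1))\qquad\text{as }H\to\infty.
$$

So, after excluding countably many more $\mu_0$, the kernel of $F'(p_0)$ is spanned by a single unit vector $\zeta$, corresponding to $n=m=1$.

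Apply Proposition 7 to

$$
\mathcal P(p,\lambda)=\big(F(p)-\lambda\zeta,\ (U,\zeta)_{L^2},\ h,\ \kappa-\kappa_0\big).
$$

To check injectivity, note that $F$ vanishes at all flat states. As before, a kernel vector therefore has $\dot\lambda=0$, $\dot U=0$ and $\dot h=0$. Then (18) gives $\dot\mu=\dot\tau=0$.

Repeat the argument of Section 6 with $h$ in place of $\mu$. On $\mathcal P^{-1}(0,\varepsilon,h,0)$ we get $\lambda=\varepsilon\tilde\lambda(\varepsilon,h)$, where

$$
\tilde\lambda(0,h_0)=0,\qquad \partial_h\tilde\lambda(0,h_0)=(\partial_hF'\zeta,\zeta)_{L^2}>0 .
$$

The inequality holds because the flat symbol $|\xi|\tanh(h|\xi|)$ has positive $h$-derivative. This yields the curve $p(\varepsilon)$, and a constant rescaling of $\varepsilon$ gives the stated expansion.

For small $\varepsilon\ne0$ we have $\partial_h\lambda\ne0$ on the curve. Hence

$$
(F,\ \kappa,\ \varepsilon)\ \text{ are local coordinates on }\mathcal M\text{ near }p(\varepsilon), \tag{24}
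$$

where $\varepsilon$ is regarded as a multiple of $(U,\zeta)_{L^2}$.

### 7.2 Compactness

**Lemma 11.** *There is an absolute constant $s_*$ with the following property. If $\mathcal N_{s_*}$ and $1/\operatorname{dist}(\kappa,q^{-1}\mathbb Z)$ are bounded on a set of solutions in $\mathcal M$, then that set is bounded in every $H^s$.*

*Proof.* Take $d$ so large that $P$ in (13) has order $d$, and let $s_*=9d+1$. We show that a bound in $H^s$, with $s\ge s_*$, implies a bound in $H^{s+1/4}$.

Let $N$ be a large dyadic number and $A=N^{3/4}$. Let $U^\flat$ be the truncation of $U$ to frequencies at most $A$, and put $v=U-U^\flat$. Then

$$
\|v\|_i\le CA^{i-s}\quad(i\le s),\qquad \|U^\flat\|_i\le C_iA^{i-s}\quad(i\ge s).
$$

By their formulas and (T1), the quantities $r$, $\kappa$, $\min V_1$ and $\min a$ are uniformly Lipschitz in $(U,\mu)\in H^d\times\mathbb R$ near the given set. Also $\partial_\mu r$ is bounded below there. So there is $\mu^\flat$ with $|\mu^\flat-\mu|\le C\|v\|_d$ such that

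$$
p^\flat=(U^\flat,\mu^\flat,\tau,h)\in\mathcal M,
$$

and Proposition 6 holds at $p^\flat$ with uniform constants.

Taylor's formula gives

$$
0=F(U^\flat,\mu,\tau,h)+F'(p^\flat)v+\mathcal Q,\qquad\|\mathcal Q\|_{2d}\le C\|v\|_{3d}^2 .
$$

By (13) at $p^\flat$,

$$
v=-PF(U^\flat,\mu,\tau,h)-P\mathcal Q+Kv .
$$

The three terms satisfy

$$
\|PF(U^\flat,\mu,\tau,h)\|_i\le C_iA^{i+2d}\quad(i\ge d),\qquad \|P\mathcal Q\|_d\le CA^{6d-2s},
$$

$$
\|Kv\|_{s+1/2}\le C(1+A^{d+1/2}A^{d-s})\le C .
$$

The dyadic blocks of $U$ and $v$ at frequency $N$ coincide. Their $L^2$ norm is therefore at most

$$
C_iN^{-i}A^{i+2d}+CA^{6d-2s}+CN^{-s-1/2}.
$$

For $i$ large and $s\ge9d+1$, this is $O(N^{-s-1/2})$. Summing over $N$ gives the bound in $H^{s+1/4}$. ∎

### 7.3 Continuation

Let $\mathcal Z$ be the set of three-dimensional solutions in $\mathcal M$ with $\kappa=\kappa_0$. Put

$$
p_1=p(\varepsilon_1),\qquad\mathcal A=\{p(\varepsilon):0<\varepsilon<\varepsilon_1\}.
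$$

By (24), $\mathcal A$ is open in $\mathcal Z$. Let $\mathcal C$ be the component of $\mathcal Z\setminus\mathcal A$ containing $p_1$.

Suppose that both alternatives of Theorem 2 fail. By Lemma 11, $\mathcal C$ is then compact. We obtain a contradiction from a finite-dimensional reduction and the classical mod 2 argument.

**Reduction.** Let $p\in\mathcal C$. Suppose that $\mathcal E$ is finite-dimensional and that $(\dot p,\dot e)\mapsto dF(p)\dot p-\dot e$ is onto. By Proposition 6, its kernel has dimension $2+\dim\mathcal E$. Choose $g$ linear in a chart and injective on this kernel.

Proposition 7 then shows two things. Surjectivity persists near $p$, and $\{F\in\mathcal E\}$ is a manifold of dimension $2+\dim\mathcal E$ near $p$.

At each $p$, the space $\mathcal E=\ker F'(p)$ gives surjectivity. By compactness, a finite sum $\mathcal E$ of such spaces works on all of $\mathcal C$. Thus $\mathcal C$ has a neighbourhood $\mathcal Y$ in $\{p\in\mathcal M:F(p)\in\mathcal E\}$ that is a manifold of dimension $2+\dim\mathcal E$ and on which $\eta_y\not\equiv0$.

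The smooth map

$$
\Theta=(F,\kappa-\kappa_0):\mathcal Y\to\mathcal E\times\mathbb R
$$

has zero set $\mathcal Z\cap\mathcal Y$. Its target has dimension $\dim\mathcal Y-1$. By (24), $(\Theta,\varepsilon)$ are coordinates on $\mathcal Y$ near $p_1$.

**Counting endpoints.** The set $\mathcal C$ is a compact component of the locally compact space $\Theta^{-1}(0)\setminus\mathcal A$. It is therefore contained in a compact, relatively open subset $\mathcal K$ of that space.

Take a small half-box $\{|\Theta|\le\delta,\ \varepsilon_1\le\varepsilon\le\varepsilon_1+\delta\}$ at $p_1$, and add finitely many small closed balls whose interiors cover the rest of $\mathcal K$. This produces a compact set $\Omega\subset\mathcal Y$ such that:

- $\Omega\cap\Theta^{-1}(0)=\mathcal K$;
- $\Omega$ is a neighbourhood of every point of $\mathcal K\setminus\{p_1\}$;
- near $p_1$, $\Omega$ is the half-space $\{\varepsilon\ge\varepsilon_1\}$.

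By Sard's theorem, $\Theta$ has arbitrarily small regular values $\nu$. For a sufficiently small one, $\Theta^{-1}(\nu)$ meets the boundary of $\Omega$ only near $p_1$, where it crosses once and transversally. So $\Theta^{-1}(\nu)\cap\Omega$ is a compact one-dimensional manifold with exactly one boundary point. This is impossible, and Theorem 2 follows. ∎

**Remark 12.** The argument of Sections 7.2–7.3, with $j=1$ and $\Theta=F$, also continues each deep-water curve of Theorem 1 globally. There $\kappa$ is not fixed, so one further alternative appears: $\kappa$ may approach $q^{-1}\mathbb Z$.
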